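\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Spontaneous chiral symmetry breaking for random band matrices\\ in three and more dimensions}
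\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a random Hamiltonian with chiral symmetry the density of states at the origin is an order parameter, known as the quenched chiral condensate. We prove that it does not vanish for chiral band matrices and $N$-orbital models in dimension $d\ge3$. The band width or number of orbitals is large but fixed, the volume tends to infinity first, and the spectral parameter tends to zero afterwards. The variances in nearby rows have to be comparable, which allows for exponentially decaying profiles. For real and complex Gaussian entries the condensate is at least its semicircle value, up to an error of order $1/N$. In finite volume the lower bound holds down to the eigenvalue spacing scale. We also bound the typical local density of states from below and show that the Green function at zero energy has long-range order.
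\end{abstract}

\noindent\textbf{Keywords and phrases:} chiral random matrix; random band matrix; density of states; Banks--Casher relation; supersymmetric method.

\noindent\textbf{Mathematics Subject Classification (2020):} Primary: 60B20; 82B44; Secondary: 81R40; 81Q60.

\section{Introduction}

The mean density of states of a disordered system usually carries no information about its phase. Systems with a chiral, or sublattice, symmetry are an exception. Their Hamiltonian $H$ anticommutes with a grading $\Gamma=\diag(1,-1)$, so that $\ee^{t\Gamma}H\ee^{t\Gamma}=H$ for all $t$. A spectral parameter $\ii\eta$ breaks this continuous symmetry, as a magnetic field does in a ferromagnet. The role of the magnetization is played by $\Sigma(\eta)$, the imaginary part of the averaged normalized trace of $(H-\ii\eta)^{-1}$. The symmetry is \emph{spontaneously broken} if
\begin{equation}\label{eq:SSB}
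 \liminf_{\eta\searrow0}\ \liminf_{\text{volume}\to\infty}\Sigma(\eta)>0 .
\end{equation}
By the Banks--Casher relation \cite{BC} the limit is $\pi$ times the density of states at the origin. Its positivity is the premise on which the random matrix description of small Dirac eigenvalues rests \cite{LS,SV}.

A basic class of such Hamiltonians consists of Wigner-type matrices with a bipartite variance profile. The indices are grouped into blocks of size $N$, the blocks sit on a $d$-dimensional lattice, and the variances decay with the distance. These are the sublattice models of Gade and Wegner \cite{GW,Gade}. For a doubly stochastic profile the limit $N\to\infty$ gives the semicircle law in every dimension. At fixed $N$, however, the behaviour at the origin depends on $d$. In $d=1$, for complex entries, the density is predicted to diverge or to vanish according to the parity of the number of channels \cite{BMF}. Rigorous results on the divergence can be found in \cite{KV,DSS}. In $d=2$ a divergence is predicted \cite{Gade,MDH}. For $d\ge3$ and large $N$ one expects an ordered phase in which \eqref{eq:SSB} holds with a limit close to the semicircle value $1$.

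To our knowledge \eqref{eq:SSB} has not been proved for any short-range model of this kind in $d\ge3$. The local law for bipartite profiles \cite{AEK} needs $\eta\ge N^{-1+\eps}$ and a volume that is polynomial in $N$. The delocalization results for non-chiral band matrices in $d\ge3$ from \cite{DYYY} also let the band width grow with the volume. At fixed band width in $d=3$ the density of states was analysed in \cite{DPS}, for a non-bipartite profile, where the averaged resolvent has no massless mode. Symmetry breaking is known for hyperbolic sigma models, which are simplified effective theories of band matrices \cite{SZ,DSZ}. Chiral symmetry breaking was proved in \cite{SS} for strongly coupled gauge theories with dynamical fermions. There the disorder is weighted with a fermion determinant and reflection positivity is available. Our problem is the \emph{quenched} one, in which the entries are independent.

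Here we prove \eqref{eq:SSB} for all $d\ge3$ and all sufficiently large $N$, for every doubly stochastic profile whose nearby rows are comparable. For Gaussian entries and a matrix of size $2n$ we show that
\[
 \big(\Sigma(\eta)+\eta\big)\Big(\Sigma(\eta)+\frac1{n\eta}\Big)\ \ge\ 1-\frac CN
 \qquad\text{for all volumes and all }\eta>0 .
\]
Thus one half of the Dyson equation $(\Sigma+\eta)\Sigma=1$ remains approximately valid whenever $\eta\gg1/n$, with no relation between $N$ and $n$. For log-concave entries the right-hand side is multiplied by an absolute constant. We further show that the positivity is not caused by rare events, and that the columns of the Green function at zero energy do not decay away from their source.

Our starting point is the approach of Ebke and Kr\"uger \cite{EK} to matrices with two or three blocks. They express the averaged resolvent for an arbitrary block profile as a supersymmetric integral. At the origin its action acquires a scaling symmetry, and the corresponding direction has to be treated exactly. On a lattice this direction becomes a massless field, and we replace the saddle-point analysis by three steps.

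First, we integrate out the variables of one sublattice. What remains is a probability density that is a \emph{positive} multilinear function of the rows of the matrix. Second, we show that this density hardly changes when one row is moved to an arbitrarily distant place. Third, we multiply two expressions for $\Sigma$ that transform oppositely under the scaling. The massless field then cancels in a Cauchy--Schwarz inequality, so its fluctuations never have to be estimated.

The second step shifts the rows along a random path and computes a second moment. This device is taken from the proof by Peres and Sly \cite{PS} that perturbed lattices can be deletion tolerant, and we adapt it to positive operators. It relies on the unpredictable paths of \cite{BPP,HM}, which were used to prove long-range order in \cite{AMMSS,GS}. Positive densities related to ours arise from Kac--Rice formulas for eigenvectors, see \cite{Han} for non-Hermitian band matrices in $d=1$ and \cite{FSS} for the Rosenzweig--Porter model.

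Section~\ref{sec:results} introduces the model and contains the results, together with remarks on their scope. The integral representation is derived in Section~\ref{sec:rep}. In Section~\ref{sec:comp} we compare the factors that belong to nearby rows, and in Section~\ref{sec:transport} we move a row across the system. The lower bounds are deduced in Section~\ref{sec:origin}. Appendix~\ref{app:paths} constructs the random paths.

\section{Main Results}\label{sec:results}

Let $d\ge3$ and $L,N\in\mathbb N$. We equip the torus $\Lambda=(\Z/L\Z)^d$ with the $\ell^\infty$-distance $|u-v|$ and put
\[
 \I:=\Lambda\times\{1,\dots,N\},\qquad n:=|\I|=NL^d .
\]
The block of an index $\alpha\in\I$ is denoted by $[\alpha]\in\Lambda$. We study the Hermitian $2n\times2n$ matrix
\begin{equation}\label{eq:model}
 H=\begin{pmatrix}0&T\\T^*&0\end{pmatrix},\qquad
 T=\big(\sqrt{s_{\alpha x}}\,\xi_{\alpha x}\big)_{\alpha,x\in\I}.
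\end{equation}
Greek letters label the rows of $T$ and $x$ labels its columns. The variance profile $S=(s_{\alpha x})$ is doubly stochastic and satisfies, for some $\kappa\ge1$,
\begin{equation}\label{eq:regular}
 s_{\beta x}\le\kappa\,s_{\alpha x}\qquad\text{for all }x\text{ and all }\alpha,\beta\text{ with }|[\alpha]-[\beta]|\le1 .
\end{equation}
In particular all $s_{\alpha x}$ are positive. The $\xi_{\alpha x}$ are independent copies of a random variable $\xi$ of one of the following types.
\begin{itemize}
\item[(G)] $\xi$ is a standard real or complex Gaussian. More generally, it may be such a Gaussian multiplied by an independent factor $\sigma>0$ with $\E\sigma^2=1$.
\item[(LC)] $\xi$ is real and centred, has variance one and a log-concave density, or $\xi=(\xi'+\ii\xi'')/\sqrt2$ with two independent real variables of this kind.
\end{itemize}
Throughout, $C$ is a constant that depends only on $\kappa$. We set $c_0=1$ in case (G). In case (LC), $c_0>0$ is an absolute constant.

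Two standard families satisfy \eqref{eq:regular} with $\kappa$ independent of $N$ and $L$.
\begin{itemize}
\item \emph{Orbital models.} Here $s_{\alpha x}=N^{-1}J([\alpha]-[x])$, where $J$ is the normalized periodization of $\ee^{-\mu|u|}$ with any $\mu>0$, or the kernel of $(1-\Delta)^{-1}$ on $\Lambda$.
\item \emph{Band matrices.} The indices are the points of $(\Z/WL\Z)^d$, and $s_{\alpha x}$ is the normalized periodization of $f((\alpha-x)/W)$, where $f>0$ is integrable and $\log f$ is Lipschitz. The blocks are cubes of side $W$, so $N=W^d$.
\end{itemize}

Let $\rho_L$ be the expected empirical spectral distribution of $H$. The \emph{condensate} is
\begin{equation}\label{eq:Sigma}
 \Sigma(\eta):=\frac1{2n}\,\E\im\Tr\frac1{H-\ii\eta}
 =\frac1n\,\E\Tr\frac{\eta}{\eta^2+T^*T}
 =\int_\R\frac{\eta\,\rho_L(\dd E)}{E^2+\eta^2},\qquad\eta>0 .
\end{equation}

We begin with an exact representation, which we need also for matrices in which rows have been deleted or added. A \emph{list} is a finite sequence $Y=(\alpha_1,\dots,\alpha_m)$ in $\I$, with repetitions allowed. Let $T_Y$ be the $m\times n$ matrix with independent rows whose $i$-th row has the law of row $\alpha_i$ of $T$, and let
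\[
 G_Y:=\frac{\eta}{\eta^2+T_Y^*T_Y}.
\]
Given $T_Y$, let $\psi\in\C^n$ be a circular complex Gaussian vector with covariance $G_Y$. We write $p_Y$ for the unconditional probability density of $\psi$. It does not depend on the order of the list. With $r_\alpha^*$ denoting row $\alpha$ of $T$, define
\begin{equation}\label{eq:K}
 z_\alpha(\psi):=\E\,\ee^{-|r_\alpha^*\psi|^2/\eta},\qquad
 M_\alpha(\psi):=\E\,r_\alpha r_\alpha^*\,\ee^{-|r_\alpha^*\psi|^2/\eta},\qquad
 K_\alpha(\psi):=z_\alpha(\psi)\oplus M_\alpha(\psi).
\end{equation}
In these expectations $\psi$ is fixed, and $K_\alpha(\psi)$ acts on $\C\oplus\C^n$. The following lemma is proved in Section~\ref{sec:rep}.

\begin{lemma}\label{lem:rep}
For every $m$ and $\eta>0$ there is a positive semidefinite operator $\Omega_m$ on $(\C\oplus\C^n)^{\otimes m}$ such that, for all lists $Y=(\alpha_1,\dots,\alpha_m)$,
\begin{align}
 p_Y(\psi)&=\frac{\ee^{-\eta|\psi|^2}}{\pi^n}\,[\partial_\chi\partial_{\bar\chi}]\;\ee^{\eta\chi^*\chi}
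 \prod_{i=1}^m\Big(z_{\alpha_i}(\psi)+\frac1\eta\,\chi^*M_{\alpha_i}(\psi)\chi\Big)\label{eq:susy}\\
 &=\frac{\ee^{-\eta|\psi|^2}}{\pi^n}\,\Tr\Big[\Omega_m\big(K_{\alpha_1}(\psi)\otimes\dots\otimes K_{\alpha_m}(\psi)\big)\Big].\label{eq:tensor}
\end{align}
Here $\chi$ is a vector of $n$ Grassmann variables, with the convention $[\partial_\chi\partial_{\bar\chi}]\,\ee^{\chi^*B\chi}=\det B$.
\end{lemma}

Our main theorem is a lower bound on the condensate that is uniform in the volume. It is proved, like the remaining statements of this section, in Section~\ref{sec:origin}.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $H$ be as in \eqref{eq:model}--\eqref{eq:regular}. Then for all $L$, $N$ and $\eta>0$,
\begin{equation}\label{eq:main}
 \big(\Sigma(\eta)+\eta\big)\Big(\Sigma(\eta)+\frac1{n\eta}\Big)\ \ge\ c_0\Big(1-\frac CN\Big).
\end{equation}
\end{theorem}

The measures $\rho_L$ have second moment one and are therefore tight. Passing to infinite volume at fixed $N$ gives \eqref{eq:SSB}.

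\begin{corollary}\label{cor:SSB}
Fix $d\ge3$, $\kappa$, the law of $\xi$ and $N>C$, with $C$ from \eqref{eq:main}. Put $\Sigma_*:=\sqrt{c_0(1-C/N)}$. Every weak limit point $\rho_\infty$ of $\rho_L$ as $L\to\infty$ satisfies
\begin{equation}\label{eq:infinite}
 \liminf_{\eta\searrow0}\int_\R\frac{\eta\,\rho_\infty(\dd E)}{E^2+\eta^2}\ \ge\ \Sigma_*,\qquad
 \limsup_{E\searrow0}\frac{\rho_\infty([-E,E])}{2E}\ \ge\ \frac{\Sigma_*}\pi .
\end{equation}
If $\xi$ has a bounded density and $\min_\alpha s_{\alpha\alpha}$ is bounded below uniformly in $L$, as in the two families above, then also $\rho_\infty(\{0\})=0$.
\end{corollary}

The last assertion shows that \eqref{eq:infinite} is not produced by exact zero modes. An average could still be dominated by rare configurations. To exclude this we consider the local density of states around $\alpha$,
\begin{equation}\label{eq:ldos}
 \varrho_\alpha(\eta):=\Big(\frac{\eta}{\eta^2+TT^*}\Big)_{\alpha\alpha}
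 +\sum_xs_{\alpha x}\Big(\frac\eta{\eta^2+T^*T}\Big)_{xx}.
\end{equation}
It is a weighted sum of diagonal entries of $\im(H-\ii\eta)^{-1}$ on both sublattices.

\begin{theorem}\label{thm:typical}
Under the assumptions of Theorem~\ref{thm:main} the following statements hold.
\begin{itemize}
\item[(i)] For $0<\eta\le1$ and $0<\delta\le\frac14$,
\[
 \frac1n\sum_\alpha\P\big(\varrho_\alpha(\eta)\le\delta\big)\ \le\ 4\delta+\frac C{\sqrt N}+\frac2{\delta n\eta}.
\]
\item[(ii)] Let $w^{\alpha}$ be the probability vector with entries $w^\alpha_x=|(T^{-1})_{x\alpha}|^2/\|T^{-1}e_\alpha\|^2$. For all $\alpha,\beta\in\I$, the laws of $w^\alpha$ and $w^\beta$ have total variation distance at most $C/\sqrt N$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) expresses long-range order at $\eta=0$. Suppose that $S$ is invariant under the translations of $\Lambda$. Averaging over the translates $\beta$ of $\alpha$ gives, for every $U\subset\Lambda$,
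\[
 \Big|\,\E\sum_{[x]\in U}w^\alpha_x-\frac{|U|}{|\Lambda|}\Big|\le\frac C{\sqrt N}.
\]
On average, a column of the Green function thus has about half of its weight in the half of the torus that is far from its source, however large the torus is.
\end{remark}

\begin{remark}\label{rem:scaling}
Let us make the relation to \cite{EK} explicit. For complex Gaussian entries and $a_x:=|\psi_x|^2$ we have
\[
 \frac{z_\alpha(\psi)}\eta=\frac1{\eta+\sum_xs_{\alpha x}a_x}
 =\int_0^\infty\dd a_\alpha\,\ee^{-a_\alpha(\eta+\sum_xs_{\alpha x}a_x)} .
\]
Hence $\ee^{-\eta|\psi|^2}\prod_\alpha(z_\alpha/\eta)$ is the bosonic weight of \cite[Lemma~2.1]{EK}, for blocks of size one, integrated over the row variables $a_\alpha$. At $\eta=0$ this weight is invariant under $(a_x,a_\alpha)\mapsto(va_x,a_\alpha/v)$, which is the scaling that parametrizes the line of saddle points in \cite{EK}. The first factor in \eqref{eq:main} will arise from an expectation of the $a_x$ and the second from an expectation of the $a_\alpha$. Only their product is scale invariant.
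\end{remark}

\begin{remark}
Condition \eqref{eq:regular} allows any exponential rate of decay, but it excludes profiles of strictly finite range. We prove no upper bound on $\Sigma(\eta)$, and for this reason the second statement in \eqref{eq:infinite} contains a limit superior. The assumption $d\ge3$ is used only in Lemma~\ref{lem:paths}.
\end{remark}

\section{Integral Representation in Finite Volume}\label{sec:rep}

This section contains the proof of Lemma~\ref{lem:rep}. We start as in \cite[Section~3]{EK}, but integrate out one sublattice before taking the expectation. Let $r_1^*,\dots,r_m^*$ be the rows of $T_Y$, and let $H_Y$ be built from $T_Y$ as in \eqref{eq:model}.

\subsection{Supervector Integral}
Consider the Gaussian superintegral with matrix $\eta+\ii H_Y$. Its commuting part gives the inverse of the determinant and its anticommuting part gives the determinant, so its total mass is one. When the $m$ row components of both parts are integrated out, the powers of $\eta$ cancel and the matrix is replaced by its Schur complement
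\[
 \eta+\frac1\eta T_Y^*T_Y=\eta+\frac1\eta\sum_{i=1}^mr_ir_i^*=G_Y^{-1}.
\]
The remaining integrand, as a function of the commuting column components $\psi$, is
\begin{equation}\label{eq:conditional}
 \frac1{\pi^n}[\partial_\chi\partial_{\bar\chi}]\,\ee^{-\psi^*G_Y^{-1}\psi+\chi^*G_Y^{-1}\chi}
 =\frac{\ee^{-\eta|\psi|^2}}{\pi^n}\,\det(G_Y^{-1})\prod_{i=1}^m\ee^{-|r_i^*\psi|^2/\eta}.
\end{equation}
This is the Gaussian density with covariance $G_Y$. Its expectation is therefore $p_Y(\psi)$. In particular $p_Y>0$, and
\begin{equation}\label{eq:mass}
 \int_{\C^n}p_Y(\psi)\,\dd\psi=1\qquad\text{for every list }Y .
\end{equation}

\subsection{Averaging over the Rows}
The element $\chi^*r_ir_i^*\chi$ is a product of two linear forms in Grassmann variables, so its square vanishes. Row $i$ therefore contributes the factor
\[
 \ee^{-|r_i^*\psi|^2/\eta}\Big(1+\frac1\eta\chi^*r_ir_i^*\chi\Big)
\]
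to the left-hand side of \eqref{eq:conditional}. These factors are independent, and taking their expectations gives \eqref{eq:susy}.

\subsection{Positivity of the Grassmann Integral}
We expand the determinant in principal minors,
\[
 \det(G_Y^{-1})=\eta^n\det\big(1+\eta^{-2}T_YT_Y^*\big)
 =\sum_{J\subset\{1,\dots,m\}}\eta^{n-2|J|}\det(r_i^*r_j)_{i,j\in J}.
\]
Let $\Pi_J$ be the orthogonal projection onto the antisymmetric tensors in $(\C^n)^{\otimes J}$. The Gram determinant equals $|J|!\,\Tr[\Pi_J\bigotimes_{i\in J}r_ir_i^*]$. Using the decomposition $(\C\oplus\C^n)^{\otimes m}=\bigoplus_J(\C^n)^{\otimes J}$, we obtain
\[
 \det(G_Y^{-1})=\Tr\Big[\Omega_m\bigotimes_{i=1}^m(1\oplus r_ir_i^*)\Big],\qquad
 \Omega_m:=\bigoplus_J\eta^{n-2|J|}\,|J|!\,\Pi_J\ \ge0 .
\]
We insert this into the right-hand side of \eqref{eq:conditional} and take the expectation in each tensor factor. This proves \eqref{eq:tensor}. \qed

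\section{Comparison of Nearby Rows}\label{sec:comp}

The laws of two neighbouring rows of $T$ may be nearly mutually singular, because they differ in many coordinates. The operators $K_\alpha(\psi)$, however, only involve three-dimensional marginals of these laws, and we show in this section that they are comparable. Put
\[
 D_\alpha:=\E\,r_\alpha r_\alpha^*=\diag(s_{\alpha x})_{x\in\I},\qquad A_\alpha(\psi):=\psi^*D_\alpha\psi .
\]

\begin{lemma}\label{lem:comp}
There is $\vartheta\ge1$, depending only on $\kappa$, such that the following holds for all $\eta>0$ and $\psi\in\C^n$. The operators $K_\alpha(\psi)$ are positive definite,
\begin{equation}\label{eq:comp}
 K_\beta(\psi)\le\vartheta\,K_\alpha(\psi)\qquad\text{whenever }|[\alpha]-[\beta]|\le15,
\end{equation}
and
\begin{equation}\label{eq:zlower}
 \frac{z_\alpha(\psi)}\eta\ge\frac{c_0}{\eta+A_\alpha(\psi)} .
\end{equation}
\end{lemma}

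For the proof we regard $r_\alpha$ as a real vector, of dimension $n$ for real entries and $2n$ for complex entries. Its covariance $B_\alpha$ is diagonal and positive definite. With $\lambda:=\kappa^{15}$, condition \eqref{eq:regular} gives
\begin{equation}\label{eq:B}
 \lambda^{-1}B_\alpha\le B_\beta\le\lambda B_\alpha\qquad\text{if }|[\alpha]-[\beta]|\le15 .
\end{equation}
We write $|r^*\psi|^2/\eta=\frac12\langle r,Qr\rangle$. The real matrix $Q\ge0$ has rank at most two, and $\frac12\Tr B_\alpha Q=A_\alpha/\eta$. For a real vector $l$ set
\[
 m_\alpha(l):=\E\,\langle l,r_\alpha\rangle^2\,\ee^{-\langle r_\alpha,Qr_\alpha\rangle/2}.
\]
For $f\in\C^n$ we have $f^*M_\alpha f=m_\alpha(l_1)+m_\alpha(l_2)$, where $\langle l_1,r\rangle=\re f^*r$ and $\langle l_2,r\rangle=\im f^*r$. This is positive for $f\ne0$, since $r_\alpha$ has a density. To prove \eqref{eq:comp} it therefore suffices to compare $z_\beta$ with $z_\alpha$ and $m_\beta(l)$ with $m_\alpha(l)$.

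\subsection{Case (G)}
For Gaussian entries,
\[
 z_\alpha=\det\big(1+Q^{1/2}B_\alpha Q^{1/2}\big)^{-1/2},\qquad
 m_\alpha(l)=z_\alpha\,\big\langle l,(B_\alpha^{-1}+Q)^{-1}l\big\rangle .
\]
Since $Q$ has rank at most two, \eqref{eq:B} implies $z_\beta\le\lambda z_\alpha$. It also implies $(B_\beta^{-1}+Q)^{-1}\le\lambda(B_\alpha^{-1}+Q)^{-1}$. This proves \eqref{eq:comp} with $\vartheta=\lambda^2$. If $q_1,q_2\ge0$ are the two eigenvalues of $Q^{1/2}B_\alpha Q^{1/2}$ that may be non-zero, then
\[
 z_\alpha^{-1}=\sqrt{(1+q_1)(1+q_2)}\le1+\frac{q_1+q_2}2=1+\frac{A_\alpha}\eta ,
\]
which is \eqref{eq:zlower} with $c_0=1$.

If the entries contain factors $\sigma$, we realize the two rows with the same factors $(\sigma_x)$ and condition on them. The conditional variances $s_{\alpha x}\sigma_x^2$ and $s_{\beta x}\sigma_x^2$ still satisfy \eqref{eq:B}. Averaging over $(\sigma_x)$ preserves \eqref{eq:comp}. It preserves \eqref{eq:zlower} by Jensen's inequality.

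\subsection{Case (LC)}
We use two standard facts, see \cite[Section~5]{LV} and \cite{KS}. Marginals of log-concave densities are log-concave. Moreover, there are absolute constants $c_1,C_1>0$ such that every centred log-concave density $f$ on $\R^k$, $k\le3$, with identity covariance satisfies
\[
 c_1\mathbf 1_{\{|y|\le c_1\}}\le f(y)\le C_1\ee^{-c_1|y|}.
\]
After a change of the constants this gives
\begin{equation}\label{eq:sandwich}
 \prod_{i=1}^kw_-(y_i)\le f(y)\le\prod_{i=1}^kw_+(y_i),\qquad
 w_-:=c_1\mathbf 1_{[-c_1,c_1]},\quad w_+(y):=C_1\ee^{-c_1|y|}.
\end{equation}

The vector $X=B_\alpha^{-1/2}r_\alpha$ is centred and log-concave with identity covariance. Choose orthonormal eigenvectors $v_1,\dots,v_k$, $k\le3$, of $B_\alpha^{1/2}QB_\alpha^{1/2}$ whose span contains both the range of this matrix and the vector $B_\alpha^{1/2}l$. Let $q_i\ge0$ be the corresponding eigenvalues, $b_i:=\langle v_i,B_\alpha^{1/2}l\rangle$ and $X_i:=\langle v_i,X\rangle$. Then
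\[
 z_\alpha=\E\,\ee^{-\sum_iq_iX_i^2/2},\qquad
 m_\alpha(l)=\E\Big(\sum_ib_iX_i\Big)^2\ee^{-\sum_iq_iX_i^2/2},
\]
and the density of $(X_1,\dots,X_k)$ obeys \eqref{eq:sandwich}. Both integrands are non-negative, so we may replace this density by its bounds. The mixed terms $b_ib_j$ then integrate to zero because $w_\pm$ are even. Uniformly in $q\ge0$ we have
\[
 \int_\R y^{2j}\ee^{-qy^2/2}w_\pm(y)\,\dd y\asymp(1+q)^{-1/2-j},\qquad j=0,1,
\]
where $\asymp$ means equality up to absolute constant factors. Consequently
\[
 z_\alpha\asymp\prod_i(1+q_i)^{-1/2},\qquad
 m_\alpha(l)\asymp\prod_i(1+q_i)^{-1/2}\sum_i\frac{b_i^2}{1+q_i}.
\]
The right-hand sides are the values for a Gaussian row with covariance $B_\alpha$. The claims thus follow from case (G), and Lemma~\ref{lem:comp} is proved. \qed

\section{Transport of a Row}\label{sec:transport}

We write $Y+\alpha$ for the list $Y$ with $\alpha$ appended. The aim of this section is to show that the law of $\psi$ hardly depends on where one additional row is placed.

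\begin{proposition}\label{prop:transport}
Let $Y$ be a list that has at least $N/2$ entries in every block. Then for all $\alpha,\beta\in\I$ and all $\eta>0$,
\[
 \int_{\C^n}\big(\sqrt{p_{Y+\alpha}}-\sqrt{p_{Y+\beta}}\big)^2\,\dd\psi\le\frac CN .
\]
\end{proposition}

\subsection{A Second Moment Bound}
Let $Z=(\alpha_1,\dots,\alpha_m)$ be a list. A \emph{local modification} of $Z$ consists of a set $J\subset\{1,\dots,m\}$ of positions and a list $\widetilde Z=(\beta_1,\dots,\beta_m)$ such that $\beta_i=\alpha_i$ for $i\notin J$ and $|[\beta_i]-[\alpha_i]|\le15$ for $i\in J$.

\begin{lemma}\label{lem:second}
Let $(J,\widetilde Z)$ be a random local modification of $Z$, and let $(J',\widetilde Z')$ be an independent copy. Denote the expectation over them by $\mathbf E$ and put $\bar p:=\mathbf E\,p_{\widetilde Z}$. Then
\[
 \int\big(\sqrt{\bar p}-\sqrt{p_Z}\big)^2\dd\psi\le\int\frac{\bar p^{\,2}}{p_Z}\,\dd\psi-1\le\mathbf E\,\vartheta^{2|J\cap J'|}-1 .
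\]
\end{lemma}

\begin{proof}
The first inequality follows from $(\sqrt{\bar p}-\sqrt{p_Z})^2\le(\bar p-p_Z)^2/p_Z$ and \eqref{eq:mass}. For the second we fix $\psi$, put $\mathcal K:=\bigotimes_iK_{\alpha_i}$ and define the positive linear functional
\[
 \omega(X):=\frac{\ee^{-\eta|\psi|^2}}{\pi^n}\Tr\big[\Omega_m\,\mathcal K^{1/2}X\,\mathcal K^{1/2}\big].
\]
Let
\[
 R_i:=K_{\alpha_i}^{-1/2}K_{\beta_i}K_{\alpha_i}^{-1/2},\qquad R:=\bigotimes_iR_i,
\]
and define $R_i'$ and $R'$ in the same way from $\widetilde Z'$. By Lemma~\ref{lem:comp} we have $0\le R_i\le\vartheta$, and $R_i=1$ for $i\notin J$. By \eqref{eq:tensor} we have $\omega(1)=p_Z$ and $\omega(R)=p_{\widetilde Z}$. The Cauchy--Schwarz inequality for $\omega$, applied to the Hermitian operator $\mathbf ER$, gives
\begin{equation}\label{eq:CS}
 \bar p^{\,2}=\omega(\mathbf ER)^2\le\omega(1)\,\omega\big((\mathbf ER)^2\big)
 =p_Z\;\mathbf E\,\omega\Big(\frac{RR'+R'R}2\Big).
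\end{equation}
We split the tensor factors and write $RR'=P\otimes V$, where
\[
 P:=\bigotimes_{i\notin J\cap J'}R_iR_i',\qquad V:=\bigotimes_{i\in J\cap J'}R_iR_i' .
\]
Each factor of $P$ equals $R_i$, $R_i'$ or $1$, so $P\ge0$. Moreover $\|V\|\le\vartheta^{2|J\cap J'|}$. It follows that
\[
 \frac{RR'+R'R}2=P\otimes\frac{V+V^*}2\le\vartheta^{2|J\cap J'|}\,P\otimes1 .
\]
Let $Z''$ be the list that agrees with $\widetilde Z$ on $J\setminus J'$, with $\widetilde Z'$ on $J'\setminus J$, and with $Z$ elsewhere. Another application of \eqref{eq:tensor} shows that $\omega(P\otimes1)=p_{Z''}$. Hence \eqref{eq:CS} yields
\[
 \frac{\bar p(\psi)^2}{p_Z(\psi)}\le\mathbf E\Big[\vartheta^{2|J\cap J'|}\,p_{Z''}(\psi)\Big].
\]
The list $Z''$ does not depend on $\psi$. We integrate over $\psi$ and use \eqref{eq:mass} for $Z''$.
\end{proof}

\subsection{Shifting Rows along a Path}
We now prove Proposition~\ref{prop:transport}. Let $\eps:=2\vartheta^2/N$. We may assume $\eps\le1/500$, because the integral in the proposition never exceeds $2$.

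Write $Y=(\alpha_1,\dots,\alpha_m)$, and let $u_0=[\alpha],u_1,\dots,u_\ell=[\beta]$ be the random path of distinct blocks from Lemma~\ref{lem:paths}. Given the path, choose positions $i_0,\dots,i_\ell\in\{1,\dots,m\}$ independently, with $i_t$ uniform among the positions $i$ such that $[\alpha_i]=u_t$. In the list $Y+\alpha$ we make the replacements
\[
 \alpha_{i_0}\to\alpha_{i_1},\qquad\alpha_{i_1}\to\alpha_{i_2},\qquad\dots,\qquad
 \alpha_{i_{\ell-1}}\to\alpha_{i_\ell},\qquad\alpha_{i_\ell}\to\beta
\]
at the positions in $J:=\{i_0,\dots,i_\ell\}$. This is a local modification. Up to order, the new list is $Y+\alpha+\beta$ with the entry at position $i_0$ deleted. Thus $\bar p$ is the average of the densities of these lists over a uniform position $i_0$ of $Y$ in the block $[\alpha]$.

Consider two independent copies of the construction, and let $I$ be the set of blocks visited by both paths. Given the paths, the blocks of $I$ contribute to $J\cap J'$ independently, each with probability at most $2/N$. Lemma~\ref{lem:paths} therefore gives
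\[
 \mathbf E\,\vartheta^{2|J\cap J'|}\le\mathbf E\,(1+\eps)^{|I|}\le1+400\eps .
\]
By Lemma~\ref{lem:second}, $\|\sqrt{\bar p}-\sqrt{p_{Y+\alpha}}\|_{L^2}^2\le400\eps$.

The same mixture $\bar p$ is obtained from the list $Y+\beta$ by the single replacement $\alpha_{i_0}\to\alpha$. This is a local modification with $J=\{i_0\}$, so Lemma~\ref{lem:second} gives $\|\sqrt{\bar p}-\sqrt{p_{Y+\beta}}\|_{L^2}^2\le\eps$. The triangle inequality in $L^2$ completes the proof. \qed

\section{Lower Bounds at the Origin}\label{sec:origin}

It remains to prove Theorem~\ref{thm:main}, Corollary~\ref{cor:SSB} and Theorem~\ref{thm:typical}. After enlarging $C$ we may assume $N\ge4$.

\subsection{One Additional Row}
Fix any $\beta\in\I$. Let $T^+$ be the $(n+1)\times n$ matrix obtained from $T$ by appending an independent copy of row $\beta$. For $\alpha\in\I$, let $T^{(\alpha)}$ be $T^+$ without the original row $\alpha$. We denote by $G$, $G^+$ and $G^{(\alpha)}$ the matrix $\eta(\eta^2+X^*X)^{-1}$ for $X=T$, $T^+$ and $T^{(\alpha)}$, respectively. Then
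\begin{equation}\label{eq:order}
 G^+\le G,\qquad G^+\le G^{(\alpha)},\qquad\Tr(G-G^+)\le\frac1\eta .
\end{equation}
The last bound holds because $G-G^+$ has rank at most one and norm at most $1/\eta$. We also put
\[
 t_\alpha:=\Tr D_\alpha G,\qquad
 g_\alpha:=\Big(\frac\eta{\eta^2+TT^*}\Big)_{\alpha\alpha},\qquad
 g_\alpha^+:=\Big(\frac\eta{\eta^2+T^+(T^+)^*}\Big)_{\alpha\alpha},
\]
so that $\varrho_\alpha=g_\alpha+t_\alpha$. Since $\sum_\alpha D_\alpha=1$ and $T$ is square,
\begin{equation}\label{eq:traces}
 \sum_\alpha t_\alpha=\sum_\alpha g_\alpha=\Tr G .
\end{equation}
The Schur complement formula gives
\begin{equation}\label{eq:schur}
 g_\alpha^+=\frac1{\eta+r_\alpha^*G^{(\alpha)}r_\alpha},
\end{equation}
where $r_\alpha$ is independent of $G^{(\alpha)}$. The same formula holds for $g_\alpha$, with $G^{(\alpha)}$ replaced by the larger matrix in which the appended row is omitted. Hence $g_\alpha\le g_\alpha^+$. The matrix $T^+(T^+)^*$ has the eigenvalues of $(T^+)^*T^+$ and one additional zero, so $\sum_{\alpha\in\I}g_\alpha^+\le\Tr G^++1/\eta$. Together with \eqref{eq:order} and \eqref{eq:traces} this shows
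\begin{equation}\label{eq:gplus}
 g_\alpha^+-g_\alpha\ge0,\qquad\sum_{\alpha\in\I}(g_\alpha^+-g_\alpha)\le\frac1\eta .
\end{equation}

Let $p$ and $q_\alpha$ be the densities of $\psi$ that belong to $T$ and $T^{(\alpha)}$. If $Y$ lists $\I\setminus\{\alpha\}$, then $p=p_{Y+\alpha}$ and $q_\alpha=p_{Y+\beta}$. Proposition~\ref{prop:transport} therefore implies
\begin{equation}\label{eq:close}
 \Big(\int\sqrt{p\,q_\alpha}\,\dd\psi\Big)^2\ge1-\frac CN,\qquad
 \frac12\int|p-q_\alpha|\,\dd\psi\le\frac C{\sqrt N}.
\end{equation}

\subsection{The Condensate}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\psi$ is a circular complex Gaussian vector with covariance $X$ and $r$ is fixed, then
\[
 \E A_\alpha(\psi)=\Tr D_\alpha X,\qquad\E\,\ee^{-|r^*\psi|^2/\eta}=\frac\eta{\eta+r^*Xr}.
\]
We use the first identity with $X=G$ and the second with $X=G^{(\alpha)}$ and $r=r_\alpha$. By \eqref{eq:schur} and \eqref{eq:K},
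\[
 \eta+\E t_\alpha=\int(\eta+A_\alpha)\,p\,\dd\psi,\qquad
 \E g_\alpha^+=\int\frac{z_\alpha}\eta\,q_\alpha\,\dd\psi .
\]
These are the two expectations announced in Remark~\ref{rem:scaling}. By \eqref{eq:zlower}, the product of $\eta+A_\alpha$ and $z_\alpha/\eta$ is at least $c_0$ for every $\psi$. The Cauchy--Schwarz inequality and \eqref{eq:close} give
\[
 (\eta+\E t_\alpha)\,\E g_\alpha^+\ge c_0\Big(\int\sqrt{p\,q_\alpha}\,\dd\psi\Big)^2\ge c_0\Big(1-\frac CN\Big)
\]
for every $\alpha$. A second application of the Cauchy--Schwarz inequality, now to the sum over $\alpha$, yields
\[
 \Big(\eta+\frac1n\sum_\alpha\E t_\alpha\Big)\Big(\frac1n\sum_\alpha\E g_\alpha^+\Big)\ge c_0\Big(1-\frac CN\Big).
\]
By \eqref{eq:traces} the first factor equals $\eta+\Sigma(\eta)$. By \eqref{eq:gplus} the second is at most $\Sigma(\eta)+1/(n\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SSB}]
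Let $\Sigma_\infty(\eta)$ be the integral in \eqref{eq:infinite}. For fixed $\eta$ it is the limit of $\Sigma(\eta)$ along the subsequence that defines $\rho_\infty$. Hence \eqref{eq:main} gives $(\Sigma_\infty+\eta)\Sigma_\infty\ge\Sigma_*^2$, and so $\Sigma_\infty(\eta)\ge\Sigma_*-\eta$. Next,
\[
 \Sigma_\infty(\eta)=\int_0^\infty\frac{2\eta E}{(E^2+\eta^2)^2}\,\rho_\infty([-E,E])\,\dd E .
\]
If $\rho_\infty([-E,E])\le2bE$ for all small $E$, this identity implies $\limsup_{\eta\searrow0}\Sigma_\infty(\eta)\le\pi b$. Thus $b\ge\Sigma_*/\pi$, which completes the proof of \eqref{eq:infinite}.

The absence of an atom follows from the standard log-H\"older argument, cf.\ \cite{CS}. Since $\xi$ has a bounded density, $\inf_{b\in\C}\E\log|\xi+b|>-\infty$. A principal minor of $T$ is an affine function of each of its diagonal variables $\xi_{\alpha\alpha}$, with slope $\sqrt{s_{\alpha\alpha}}$ times a smaller principal minor. Induction on the size gives $\E\log|\det T|\ge-C'n$ with $C'$ independent of $L$. This means $\int\log|E|\,\rho_L(\dd E)\ge-C'$. The contribution of $|E|\ge1$ is at most $\int E^2\rho_L(\dd E)=1$. Therefore $\rho_L((-E,E))\le(C'+1)/\log(1/E)$ for $0<E<1$, and this bound passes to $\rho_\infty$.
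\end{proof}

\subsection{The Local Density of States}
\begin{proof}[Proof of Theorem~\ref{thm:typical}(i)]
For $X\ge0$ let $F_\alpha(X):=\det(1+D_\alpha^{1/2}XD_\alpha^{1/2})^{-1}$. This is the expectation of $\ee^{-A_\alpha(\psi)}$ when $\psi$ has covariance $X$. It satisfies
\[
 1-\Tr D_\alpha X\le F_\alpha(X)\le\frac1{1+\Tr D_\alpha X},\qquad
 0\le F_\alpha(X')-F_\alpha(X)\le\Tr D_\alpha(X-X')\quad\text{for }0\le X'\le X .
\]
By \eqref{eq:close} we have $\E F_\alpha(G)-\E F_\alpha(G^{(\alpha)})\le C/\sqrt N$. Using \eqref{eq:order} and $\sum_\alpha D_\alpha=1$ we conclude that
\[
 \frac1n\sum_\alpha\E\big[F_\alpha(G^+)-F_\alpha(G^{(\alpha)})\big]\le\frac C{\sqrt N}+\frac1{n\eta}.
\]
The bracket is non-negative because $G^+\le G^{(\alpha)}$. Put $\tau_\alpha:=\Tr D_\alpha G^{(\alpha)}$. If $t_\alpha\le\frac14$ and $\tau_\alpha>1$, then $F_\alpha(G^+)\ge F_\alpha(G)\ge\frac34$ and $F_\alpha(G^{(\alpha)})\le\frac12$. Hence
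\begin{equation}\label{eq:e1}
 \frac1n\sum_\alpha\P\big(t_\alpha\le\tfrac14,\ \tau_\alpha>1\big)\le\frac{4C}{\sqrt N}+\frac4{n\eta}.
\end{equation}
By \eqref{eq:schur}, the conditional expectation of $1/g_\alpha^+$ given $T^{(\alpha)}$ is $\eta+\tau_\alpha$. Markov's inequality and \eqref{eq:gplus} give
\begin{equation}\label{eq:e2}
 \P\big(g_\alpha^+\le2\delta,\ \tau_\alpha\le1\big)\le4\delta,\qquad
 \frac1n\sum_\alpha\P\big(g_\alpha^+-g_\alpha\ge\delta\big)\le\frac1{\delta n\eta}.
\end{equation}
If $\varrho_\alpha\le\delta$, then $t_\alpha\le\frac14$ and $g_\alpha\le\delta$, so one of the three events in \eqref{eq:e1} and \eqref{eq:e2} occurs. Since $4\le1/\delta$, adding the three bounds proves the claim.
\end{proof}

\subsection{The Green Function at Zero Energy}
\begin{proof}[Proof of Theorem~\ref{thm:typical}(ii)]
The entries of $T$ have densities, so $T$ is almost surely invertible. Let $\alpha\ne\beta$ and let $Y$ list $\I\setminus\{\alpha,\beta\}$. We may take for $T_{Y+\beta}$ the matrix $T$ without row $\alpha$. Its kernel is spanned by the unit vector $v:=T^{-1}e_\alpha/\|T^{-1}e_\alpha\|$, and therefore $\eta G_{Y+\beta}\to vv^*$ almost surely as $\eta\searrow0$. Under $p_{Y+\beta}$ the vector $\sqrt\eta\,\psi$ thus converges in law to $v$ times an independent standard complex Gaussian. It follows that $(|\psi_x|^2/|\psi|^2)_x$ converges in law to $w^\alpha$.

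In the same way, under $p_{Y+\alpha}$ this vector converges in law to $w^\beta$. By Proposition~\ref{prop:transport} the two densities have total variation distance at most $C/\sqrt N$ for every $\eta>0$. The total variation distance is lower semicontinuous under weak convergence, and the claim follows.
\end{proof}

\appendix
\section{Random Paths with Few Intersections}\label{app:paths}

Path measures with exponential intersection tails in $\Z^3$ were found in \cite{BPP}, and versions with two fixed endpoints are used in \cite{AMMSS,GS}. We include a short construction on the torus. It follows the idea of \cite{HM} to add independent perturbations on all dyadic scales.

\begin{lemma}\label{lem:paths}
Let $d\ge3$, $u,v\in\Lambda$ and $\ell=|u-v|$. There is a random sequence of distinct points $u_0=u,u_1,\dots,u_\ell=v$ in $\Lambda$ with $|u_{t+1}-u_t|\le15$ such that the set $I$ of points common to two independent copies satisfies
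\[
 \mathbf E\,(1+\eps)^{|I|}\le1+400\eps\qquad\text{for }0\le\eps\le\tfrac1{500}.
\]
\end{lemma}

The case $\ell=0$ is trivial. Otherwise we use the symmetries of the torus to assume that $u=0$ and $v=(\ell,v_2,\dots,v_d)$ with integers $|v_k|\le\ell\le L/2$.

\paragraph{Step 1: Definition of the path}
Consider all pairs $(j,c)$ with $j\in\{0,1,\dots\}$, $c\in2^j\Z$ and $[c-2^j,c+2^j]\subset[0,\ell]$. Let $U_{j,c}$ be independent and uniform on $[0,1]$, and set
\[
 X(t):=\sum_{(j,c)}2^{-j/4}\,\big(2^j-|t-c|\big)_+\,U_{j,c},\qquad0\le t\le\ell .
\]
Then $X(0)=X(\ell)=0$. For each $j$ at most two terms are non-zero at a given point, so $X$ has Lipschitz constant at most $2\sum_{j\ge0}2^{-j/4}<13$. With independent copies $X_2,\dots,X_d$ of $X$ we define
\[
 u_t:=\Big(t,\ \big\lfloor tv_2/\ell+X_2(t)\big\rfloor,\ \dots,\ \big\lfloor tv_d/\ell+X_d(t)\big\rfloor\Big)\bmod L,\qquad t=0,\dots,\ell .
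\]
The endpoints and the step sizes are as required. The first coordinate determines $t$. Hence the points are distinct, and two copies can meet only at equal times.

\paragraph{Step 2: Anticoncentration}
Fix integers $0=t_0<t_1<\dots<t_k<\ell$ and put $h_i:=\min(t_i-t_{i-1},\ell-t_i)$. We select one pair $(j_i,c_i)$ for each $i\ge1$. If $h_i=1$, let $j_i=0$. Otherwise let $j_i$ be maximal with $2^{j_i+1}\le h_i$. In both cases $2^{j_i}>h_i/4$. Let $c_i$ be a multiple of $2^{j_i}$ nearest to $t_i$.

The corresponding term of $X$ is supported in $[t_i-h_i,t_i+h_i]\subset[t_{i-1},\ell]$, so it vanishes at $t_1,\dots,t_{i-1}$. The coefficient $\lambda_i$ of $U_{j_i,c_i}$ in $X(t_i)$ satisfies
\[
 \frac{h_i^{3/4}}6\le\frac{2^{3j_i/4}}2\le\lambda_i\le L .
\]
In particular the selected pairs are distinct. If $U$ is uniform on $[0,1]$, $b\in\R$ and $0<\lambda\le L$, then $\lfloor b+\lambda U\rfloor$ lies in a given residue class modulo $L$ with probability at most $1/\lambda$. We condition on all variables that were not selected and integrate over the selected ones in the order $i=k,\dots,1$. Doing this for the two independent coordinates $X_2$ and $X_3$, we find that for all $y_1,\dots,y_k\in\Lambda$
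\begin{equation}\label{eq:anti}
 \mathbf P\big(u_{t_i}=y_i\text{ for }i=1,\dots,k\big)\le\prod_{i=1}^k36\,h_i^{-3/2}.
\end{equation}

\paragraph{Step 3: Summation}
Let $(u'_t)$ be an independent copy. The two endpoints always belong to $I$. Expanding the product over the remaining times gives
\[
 \mathbf E\,(1+\eps)^{|I|}=(1+\eps)^2\sum_{k\ge0}\eps^k\sum_{0<t_1<\dots<t_k<\ell}\mathbf P\big(u_{t_i}=u'_{t_i}\text{ for }i=1,\dots,k\big).
\]
We condition on $(u_t')$, apply \eqref{eq:anti}, and sum over $t_k,\dots,t_1$ in this order. Each sum contributes at most $36\cdot2\sum_{h\ge1}h^{-3/2}\le216$. For $\eps\le1/500$ we arrive at
\[
 \mathbf E\,(1+\eps)^{|I|}\le\frac{(1+\eps)^2}{1-216\eps}\le1+400\eps ,
\]
which proves Lemma~\ref{lem:paths}. \qed

\end{document}
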